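\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\epsilon}
\newcommand{\del}{\partial}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\fh}{\mathfrak h}
\newcommand{\IP}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Ricci-flat five-manifolds and codimension four singularities]{Ricci-flat five-manifolds with a codimension four singularity at infinity}
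\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every nontrivial finite $\Gamma\subset SU(2)$ we construct complete Ricci-flat five-manifolds with holonomy $SO(5)$ whose tangent cone at infinity is $\R\times\R^4/\Gamma$, answering a question of Huang and Ozuch. As corollaries we obtain complete Ricci-flat metrics with generic holonomy and no Killing fields, and noncollapsed degenerations whose bubbles vary along the singular set.
\end{abstract}

\maketitle

\section{Introduction}

A Riemannian metric $g$ and a closed three-form $H$ solve the generalized Einstein system when
\[
\Ric=\tfrac14H^2,\qquad d^*H=0 .
\]
The case $H=0$ is the Ricci-flat equation. Noncollapsed sequences of solutions are bounded in $L^2$ curvature, and their limits are singular only in codimension at least four. This is due to Cheeger--Naber \cite{CN} and Jiang--Naber \cite{JN} when $H=0$, and to Fu--Naber--Streets \cite{FNS} in general. The basic model singularity is the flat cone $\R^{n-4}\times\R^4/\Gamma$. The next problem is to understand how this cone can be smoothed, that is, to find the complete solutions which have it as tangent cone at infinity.

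Torsion plays no role in this problem. The contracted Bianchi identity forces $|H|$ to be constant. Under Euclidean volume growth, the $L^4$ estimate of \cite[Theorem 1.2]{FNS} on large balls then gives $H=0$. So the problem is one about Ricci-flat metrics.

In dimension four the solutions are the ALE spaces \cite{BKN,CN}, and in higher dimensions there are their products with flat space. The nonproduct examples we know of are K\"ahler, beginning with the Calabi--Yau metrics on $\C^3$ of Li \cite{Li}, Conlon--Rochon \cite{CR} and Sz\'ekelyhidi \cite{Sz}. Their construction rests on the complex Monge--Amp\`ere equation, and an irreducible Ricci-flat five-manifold has no special holonomy to exploit. Huang and Ozuch \cite{HO} showed that in dimension five a tangent cone at infinity which splits a line is the only tangent cone at infinity. They asked whether a complete Ricci-flat five-manifold can have such a cone without itself splitting a line. We show that it can.

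Fix a nontrivial finite subgroup $\Gamma\subset SU(2)$. Let $X$ be the minimal resolution of $\C^2/\Gamma$, and let $\fh$ be the Cartan subalgebra of the corresponding root system. Kronheimer \cite{Kr} constructed a hyperk\"ahler ALE manifold $X_\zeta$, diffeomorphic to $X$, for each $\zeta$ in
\[
\cP^\circ=\cP\setminus\bigcup_{\text{roots }\vartheta}\R^3\otimes\ker\vartheta,\qquad \cP=\R^3\otimes\fh .
\]
The excluded subspaces have codimension three, so a generic line in $\cP$ avoids them. Our main result turns such lines into Ricci-flat metrics.

\begin{thm}\label{t:main}
Let $\zeta_0,\zeta_1\in\cP^\circ$, and suppose the line $\ell(t)=\zeta_0+t\zeta_1$ lies in $\cP^\circ$. For every sufficiently small $\eps>0$ there is a complete Ricci-flat metric $g_\eps$ on $M=\R\times X$ with the following properties.
\begin{enumerate}
\item It has Euclidean volume growth, and its tangent cone at infinity is $\R\times\R^4/\Gamma$.
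\item Its curvature tends to zero at infinity, it contains no line, and its holonomy is $SO(5)$.
\item Fix $p\in X$ and $t\in\R$. As $\eps\to0$, the manifolds $(M,g_\eps,(t/\eps,p))$ subconverge smoothly to $\R\times X_{\ell(t)}$. For fixed $\eps$ and $x\to+\infty$, the manifolds $(M,(\eps x)^{-1}g_\eps,(x,p))$ subconverge smoothly to $\R\times X_{\zeta_1}$.
\end{enumerate}
\end{thm}

Thus every one of Kronheimer's smooth ALE spaces occurs at infinity, and the examples realize infinitely many diffeomorphism types. The theorem is an existence result for small $\eps$. We do not classify the metrics with this tangent cone.

Complete Ricci-flat metrics with generic holonomy have traditionally been found by symmetry reduction, as for B\"ohm's examples \cite{Bo}. Our construction uses no symmetry, and in general the metrics have none. We are not aware of an earlier complete Ricci-flat manifold with generic holonomy and no Killing field.

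\begin{cor}\label{c:killing}
Suppose that $\Gamma$ is not cyclic and that each $\ell(t)$ has rank at least two as a linear map $\R^3\to\fh$. Then for small $\eps$ the metric $g_\eps$ has no nonzero Killing field, and its isometry group is finite.
\end{cor}

The rank condition holds for generic lines, since $\dim\fh\geq4$ in this case. The theorem also shows that, already in dimension five, the bubble need not be locally constant along a codimension four singular set.

\begin{cor}\label{c:bubble}
As $\eps\to0$, the complete Ricci-flat manifolds $(M,\eps^2g_\eps,(0,p))$ converge to $\R\times\R^4/\Gamma$ in the pointed Gromov--Hausdorff sense. The bubble forming at the point $t$ of the singular line is $\R\times X_{\ell(t)}$.
\end{cor}

The metric $g_\eps$ is a small perturbation of $dx^2+g_{\zeta(x)}$, where $\zeta(x)\approx\ell(\eps x)$ is nearly a geodesic for the $L^2$ metric on the moduli space. The principle that slowly varying solutions follow such geodesics goes back to Manton \cite{Ma}, and was applied formally to five-dimensional gravity by Ruback \cite{Ru}. Families of ALE spaces have been used for $G_2$ metrics by Joyce--Karigiannis \cite{JK}. We solve the Einstein equation first modulo obstructions, as Biquard \cite{Bi} and Ozuch \cite{Oz} do in dimension four. The obstructions are removed fiber by fiber, as in Brendle's work on Yang--Mills connections \cite{Br}.

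In our setting the obstruction is an ordinary differential equation for $\zeta$, which must be solved on the whole line. The $L^2$ metric is flat, so the leading term is exactly $\zeta''$. The fibers grow like $|x|^{1/2}$, and this makes all the remaining terms integrable in $x$.

\section{The $L^2$ geometry of Kronheimer's family}

In this section we collect what we need about the fibers. The main points are the orthogonality relation in Lemma \ref{l:flat} and the coercivity estimate in Lemma \ref{l:coercive}.

\subsection{The universal family}

Kronheimer associates to $\Gamma$ a flat hyperk\"ahler vector space $(\mathbb M,I_i,\omega_i)$ and a compact group $G$ acting linearly on it. The moment map $\mu:\mathbb M\to\R^3\otimes\mathfrak g^*$ is quadratic, and $d\IP{\mu_i,\eta}=\omega_i(\eta^\#,\cdot)$, where $\eta^\#$ is the vector field generated by $\eta\in\mathfrak g$. The space $\fh$ is the $G$-invariant part of $\mathfrak g^*$, and $X_\zeta=\mu^{-1}(\zeta)/G$ with its quotient metric $g_\zeta$. Dilation identifies $(X_{t\zeta},g_{t\zeta})$ with $(X_\zeta,tg_\zeta)$ for $t>0$.

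Let $\cX$ be the quotient by $G$ of the set of points of $\mu^{-1}(\cP)$ with trivial stabilizer. It is a manifold, and $\pi:\cX\to\cP$ is a submersion. The orthogonal complements of the orbits define a connection $A$ on the principal $G$-bundle over $\cX$. For $v\in\fh$ let $\Theta(v)=-\IP{v,F_A}$. This is a closed two-form on $\cX$, and we write $\theta(v)$ for its restriction to the fibers of $\pi$. We use the following facts.
\begin{enumerate}
\item[(K1)] For $\zeta\in\cP^\circ$ the group $G$ acts freely on $\mu^{-1}(\zeta)$, and $X_\zeta$ is a complete hyperk\"ahler ALE manifold diffeomorphic to $X$ \cite[\S\S2--3]{Kr}.
\item[(K2)] The group $G$ acts freely on $\mu^{-1}(0)\setminus\{0\}$, and $X_0$ is isometric to $\C^2/\Gamma$ \cite[\S3]{Kr}.
\item[(K3)] The forms $\theta(v)$ are anti-self-dual \cite{GN}. For $\zeta\in\cP^\circ$, the map $v\mapsto[\theta(v)]$ is an isomorphism $\fh\to H^2(X_\zeta;\R)$ \cite[\S4]{Kr}.
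\item[(K4)] Each class in $H^2(X_\zeta;\R)$ has exactly one $L^2$ harmonic representative \cite{HHM}.
\end{enumerate}

For $u=(u_1,u_2,u_3)\in\cP$ let $V_u$ be the vector field on $\cX$ which is orthogonal to the fibers and projects to $u$. Its flow takes fibers to fibers. We write $D_u$ for the resulting Lie derivative of tensors on the fibers, and put
\[
k(u)=D_ug_\zeta .
\]

\begin{lemma}\label{l:variation}
One has $D_u\omega_i=\theta(u_i)$, and $k(u)=c\sum_i\theta(u_i)(\cdot,I_i\cdot)$ for a universal constant $c\neq0$. In particular $k(u)$ is trace-free and divergence-free, and $[\omega_i]=[\theta(\zeta_i)]$.
\end{lemma}

\begin{proof}
At a point of $\mu^{-1}(\zeta)$ with trivial stabilizer, the normal space is the orthogonal sum of the three spaces $I_j\mathfrak g^\#$. Hence $V_u$ lifts to $\sum_jI_j\xi_j^\#$, where $\IP{\xi_j^\#,\eta^\#}=u_j(\eta)$ for all $\eta$. The restriction of $\omega_i(V_u,\cdot)$ to $\mu^{-1}(\zeta)$ is therefore $-\IP{u_i,A}$. Since $u_i$ annihilates commutators, Cartan's formula gives $D_u\omega_i=\theta(u_i)$.

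As these variations are anti-self-dual, the volume form is unchanged. The variation of the conformal class is that of the subspace $\Lambda^+=\operatorname{span}(\omega_i)$, read through the parallel isomorphism $\Lambda^+\otimes\Lambda^-\cong\Sym^2_0$. This gives the formula for $k(u)$, which is divergence-free because $\theta(u_i)$ is coclosed. Finally, $[\omega_i]$ is homogeneous of degree one in $\zeta$, and we differentiate in the direction $u=\zeta$.
\end{proof}

\subsection{Scale invariant estimates}

The Euclidean norm of $\mathbb M$ descends to a smooth function $w>0$ on $\cX$. On $X_0$ it is the distance to the vertex. Fix a closed cone $\cK\subset\cP^\circ\cup\{0\}$. In the next lemma $\nabla$, $\Delta$, $\Rm$ and all norms refer to the fibers, and $D^l$ denotes $l$ derivatives in unit directions of $\cP$.

\begin{lemma}\label{l:scale}
On $\pi^{-1}(\cK)$ we have $|\zeta|\leq Cw^2$. For unit vectors $u,u'\in\cP$ and $v\in\fh$, and for fixed $j,l,s$,
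\begin{gather}
|\nabla^jD^lw|\leq Cw^{1-j-2l},\qquad |\nabla^jD^lk(u)|\leq Cw^{-2-j-2l},\label{e:generic}\\
|[V_u,V_{u'}]|+|\iota_{V_u}\Theta(v)|\leq Cw^{-3},\label{e:bracket}\\
|\nabla^jk(u)|+|\nabla^j\theta(v)|+|\nabla^j\Rm|\leq C|\zeta|w^{-4-j},\label{e:gain}\\
|\Delta w^{-s}+s(2-s)w^{-s-2}|\leq C|\zeta|w^{-s-4}.\label{e:laplace}
\end{gather}
The fibers have uniformly bounded geometry at scale $w$. The set $X_\zeta\cap\{w\leq t\}$ has volume at most $Ct^4$ and diameter at most $Ct$ in $X_\zeta$.
\end{lemma}

\begin{proof}
By (K1) and (K2), the set $\{w=1\}\cap\pi^{-1}(\cK)$ is a compact subset of the manifold $\cX$. All the tensors above are smooth and homogeneous under dilation. This gives \eqref{e:generic}, \eqref{e:bracket} and the bounded geometry.

The extra factor $|\zeta|w^{-2}$ in \eqref{e:gain} and \eqref{e:laplace} appears because the tensors there vanish on $X_0$. This is clear for $\Rm$ and for \eqref{e:laplace}. For $\theta$, and hence for $k$, note that the Euler field of $\mu^{-1}(0)$ is $A$-horizontal and preserves $A$. So it lies in the kernel of $\theta(v)$, and an anti-self-dual form with nontrivial kernel is zero.

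The volume bound follows by summing over dyadic regions. For the diameter, $|\nabla w|\geq1/2$ wherever $w^2\geq C|\zeta|$, and the rest of $X_\zeta$ has diameter at most $C|\zeta|^{1/2}$ by compactness and scaling.
\end{proof}

We will repeatedly use the consequence
\begin{equation}\label{e:integral}
\int_{X_\zeta}w^{-s}\leq C|\zeta|^{(4-s)/2},\qquad s>4 .
\end{equation}
By \eqref{e:gain} and (K3), the formula $\cG(u,u')=\int_{X_\zeta}\IP{k(u),k(u')}$ defines an inner product on $\cP$. For a symmetric tensor $h$ on $X_\zeta$ we define $\Pi h\in\cP$ by
\[
\cG(\Pi h,u)=\int_{X_\zeta}\IP{h,k(u)}\qquad\text{for all }u\in\cP .
\]
Thus $\Pi k(u)=u$.

\begin{lemma}\label{l:flat}
The inner product $\cG$ does not depend on $\zeta\in\cP^\circ$, and
\[
\Pi\big(D_uk(u)-k(u)^2\big)=0\qquad\text{for all }u\in\cP .
\]
\end{lemma}

\begin{proof}
The number $\cG(u,u')$ is a fixed multiple of $\sum_i\int\theta(u_i)\wedge\theta(u_i')$. The derivative of $\theta(v)$ along any $V_{u''}$ is $d\iota_{V_{u''}}\Theta(v)$. By Stokes' theorem, \eqref{e:bracket} and \eqref{e:gain}, $\cG$ is locally constant. The set $\cP^\circ$ is connected, so $\cG$ is constant.

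For $a,a',a''\in\cP$ put
\[
S(a,a',a'')=\int_{X_\zeta}\IP{D_ak(a'),k(a'')}-\tr\big(k(a)k(a')k(a'')\big).
\]
Differentiating $\cG(a',a'')$ in the direction $a$ shows that $S$ is antisymmetric in its last two arguments. On the other hand, $D_ak(a')-D_{a'}k(a)$ is the Lie derivative of $g_\zeta$ along the vertical field $[V_a,V_{a'}]$. By \eqref{e:bracket} it is $L^2$-orthogonal to the divergence-free tensor $k(a'')$. So $S$ is also symmetric in its first two arguments. These two symmetries force $S=0$.
\end{proof}

\subsection{The fiberwise Lichnerowicz operator}

Let $P_X=\nabla^*\nabla-2\mathring R$ be the Lichnerowicz Laplacian of $X_\zeta$, acting on sections of $\Sym^2(\R\oplus T^*X_\zeta)$. For such a section, $\Pi$ is applied to the component in $\Sym^2T^*X_\zeta$.

\begin{lemma}\label{l:coercive}
For $\zeta\in\cK\setminus\{0\}$ and compactly supported $h$,
\[
\int_{X_\zeta}|\nabla h|^2+w^{-2}|h|^2\leq C\int_{X_\zeta}\IP{P_Xh,h}+C|\zeta|^{-1}|\Pi h|^2 .
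\]
\end{lemma}

\begin{proof}
The inequality is scale invariant. Parallel transport along the fields $V_u$ shows that both sides vary continuously with $\zeta$ as quadratic forms. So it suffices to treat a fixed $\zeta$.

Let $\dot H^1$ be the completion of the compactly supported sections under $\|\nabla h\|_{L^2}$. An ALE manifold satisfies the Hardy inequality
\begin{equation}\label{e:hardy}
\int w^{-2}|h|^2\leq C\int|\nabla h|^2 .
\end{equation}
Together with \eqref{e:gain}, this shows that $\Pi$ is continuous on $\dot H^1$ and that the curvature term of $P_X$ is a compact quadratic form. It therefore suffices to show that $P_X\geq0$ with kernel $\{k(u):u\in\cP\}$.

We have the parallel decomposition
\[
\Sym^2(\R\oplus T^*X_\zeta)=\R\oplus T^*X_\zeta\oplus\R g_\zeta\oplus(\Lambda^+\otimes\Lambda^-).
\]
On the first three summands $P_X=\nabla^*\nabla$, which has no kernel by \eqref{e:hardy}. On the last it consists of three copies of the Hodge Laplacian on $\Lambda^-$. Hence $P_X\geq0$, and its kernel consists of triples of closed anti-self-dual forms $\phi\in\dot H^1$.

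Such a form tends to zero at infinity by the Sobolev inequality and elliptic estimates. The refined Kato inequality $|\nabla\phi|^2\geq\frac32|\nabla|\phi||^2$ (see \cite{CGH}) gives $(-\Delta-C|\Rm|)|\phi|^{1/2}\leq0$. Outside a compact set, $w^{-3/2}$ and $1+w^{-1}$ are positive supersolutions of this operator, by \eqref{e:gain} and \eqref{e:laplace}. Comparing with $C'w^{-3/2}+\sigma(1+w^{-1})$ and letting $\sigma\to0$ gives $\phi=O(w^{-3})$. So $\phi\in L^2$, and $\phi=\theta(v)$ for some $v$ by (K3) and (K4).
\end{proof}

\section{Approximate solutions}

In this section we associate a metric on $M$ to each path close to $\ell(\eps x)$, and we compute its Ricci curvature.

The directions of the points $\ell(t)$, together with those of $\pm\zeta_1$, form a compact subset of $\cP^\circ$. We take $\cK$ to be a closed conical neighborhood of this set. From now on $\eps$ is small, and constants depend only on $\Gamma,\zeta_0,\zeta_1$ unless indicated otherwise. Set
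\[
\rho(x)=(1+\eps^2x^2)^{1/4},\qquad b=\tfrac74,\qquad \alpha=2-b=\tfrac14 .
\]
For $\lambda:\R\to\cP$ define
\[
\|\lambda\|_s=\sup_x\ \rho(x)^s\Big(|\lambda(x)|+\rho(x)^\alpha[\lambda]_{\alpha;[x-\rho(x),x+\rho(x)]}\Big).
\]

\begin{defn}
A path $\zeta:\R\to\cP$ is \emph{admissible} if
\[
\zeta(0)=\zeta_0,\qquad \lim_{x\to+\infty}\zeta'(x)=\eps\zeta_1,\qquad \|\zeta''\|_{b+1}\leq\eps^{5/2}.
\]
\end{defn}

Since $b+1>2$, we have $\int\rho^{-b-1}dx\leq C/\eps$. So an admissible path satisfies
\begin{equation}\label{e:path}
|\zeta'-\eps\zeta_1|\leq C\eps^{3/2},\qquad |\zeta(x)-\ell(\eps x)|\leq C\eps^{1/2}|\eps x|,\qquad \|\zeta''\|_1\leq\eps .
\end{equation}
In particular $\zeta(x)\in\cK$, and $|\zeta(x)|$ is comparable to $\rho(x)^2$.

The flow of $V_{\zeta'(x)}$ identifies $X=X_{\zeta_0}$ with $X_{\zeta(x)}$. It exists for all $x$, because $w^2$ changes along it at rate at most $C\eps$. Let $\gamma_x$ be the pullback of $g_{\zeta(x)}$, and put
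\[
g=dx^2+\gamma_x\qquad\text{on }M=\R\times X .
\]
We pull back $w$, $k$ and $\Pi$ in the same way. We write $\del_x$ for the derivative of tensor components in this product, and $\nabla^X$ for the connection of $\gamma_x$. Then $1\leq\rho\leq Cw$. The function $w$ is proper and Lipschitz on $M$, so $g$ is complete.

The tensor $K=\del_x\gamma_x$ satisfies
\[
K=k(\zeta'),\qquad \del_xK=k(\zeta'')+D_{\zeta'}k(\zeta').
\]
By Lemma \ref{l:scale} and \eqref{e:path},
\begin{equation}\label{e:K}
|K|+w|\nabla^XK|\leq C\eps\rho^2w^{-4},\qquad |\del_xK|\leq C\eps\rho w^{-4},\qquad |\Rm_g|\leq C\rho^2w^{-4}.
\end{equation}

\begin{prop}\label{p:ricci}
We have $\Ric_g=-\frac12k(\zeta'')+E$, where
\[
E=-\tfrac14|K|^2dx^2-\tfrac12\big(D_{\zeta'}k(\zeta')-K^2\big).
\]
Moreover $|E|\leq C\eps^2w^{-4}$ and $\Pi E=0$.
\end{prop}

\begin{proof}
The slices are Ricci-flat, and their second fundamental form $\frac12K$ is trace-free and divergence-free. The Gauss, Codazzi and Riccati equations give $\Ric(\del_x,\del_x)=-\frac14|K|^2$, vanishing mixed components, and vertical part $-\frac12\del_xK+\frac12K^2$. Now apply \eqref{e:generic} and Lemma \ref{l:flat}.
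\end{proof}

Around $q\in M$, take a chart of the slice through $q$ at scale $cw(q)$, given by Lemma \ref{l:scale}, and multiply it by an $x$-interval of length $cw(q)$. Here $c>0$ is small and fixed. On this chart $w$ is comparable to $w(q)$. We let $C^{j,\alpha}_s$ be the space of symmetric two-tensors $h$ for which $w(q)^sh$ is bounded in $C^{j,\alpha}$ on these charts, uniformly in $q$. The norm on each chart is scale invariant, so the sup-norm part is $\sup w^s|h|_g$. Note that $C^{j,\alpha}_{s'}\subset C^{j,\alpha}_s$ for $s'\geq s$, since $w$ is bounded below.

\begin{lemma}\label{l:holder}
For fixed $s>0$,
\[
\|k(\lambda)\|_{C^{0,\alpha}_{b+2}}\leq C\|\lambda\|_b,\qquad \|E\|_{C^{0,\alpha}_{b+2}}\leq C\eps^2,\qquad \|\Pi f\|_{s-2}\leq C\|f\|_{C^{0,\alpha}_s}.
\]
The metrics $w(q)^{-2}g$ are uniformly bounded in $C^{2,\alpha}$ on the rescaled charts.
\end{lemma}

\begin{proof}
Since $b+2=4-\alpha$, a tensor has bounded $C^{0,\alpha}_{b+2}$ norm if it is $O(w^{\alpha-4})$ and its values at points of a chart at distance $d$ differ by $O(d^\alpha w^{-4})$.

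Let $\|\lambda\|_b=1$. Then $|k(\lambda)|\leq C\rho^\alpha w^{-4}$, and differences along a slice are controlled by \eqref{e:gain}. Consider two points with the same $X$-coordinate and $|x-x'|=d$. If $d\geq\max(\rho(x),\rho(x'))$, the sup bound suffices. Otherwise we use the H\"older bound for $\lambda$, together with $|\del_xk(u)|\leq C\eps|u|w^{-4}$. This proves the first estimate.

For the second, both $E$ and its first derivatives are $O(\eps^2w^{-4})$, so differences are $O(\eps^2w^{-4}\min(1,d))$. The third follows from $|k(u)|\leq C|u|\rho^2w^{-4}$, the bound on $\del_xk(u)$, and \eqref{e:integral}. The last assertion follows from \eqref{e:generic}, the formula for $\del_xK$, and the first estimate applied to $\zeta''$.
\end{proof}

\section{The linear estimate}

Let $P$ be the Lichnerowicz Laplacian of $g$, with leading term $\nabla^*\nabla$. In this section we invert $P$ modulo the tensors $k(\lambda(x))$, uniformly in $\eps$ and in the admissible path. The proof has three ingredients.
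\begin{enumerate}
\item If $\Pi h=0$, then the fiberwise projection of $Ph$ is small.
\item Where $w\gg\rho$, the function $w^{-b}$ is a barrier.
\item Where $w\leq R\rho$, a blowup argument reduces the estimate to a Liouville theorem on $\R\times X_\zeta$.
\end{enumerate}

\subsection{The fiberwise projection}

Write $P=-\del_x^2+P_X+\cE$. The operator $\cE$ has order one, and by \eqref{e:K},
\begin{equation}\label{e:error}
|\cE h|\leq C\eps\rho w^{-4}\big(\rho|\nabla h|+|h|\big).
\end{equation}
Let $\kappa(u)$ be the contravariant tensor density with $h\cdot\kappa(u)=\IP{h,k(u)}\,dV_{\gamma_x}$. For $|u|=1$, \eqref{e:generic} and \eqref{e:path} give
\[
|\del_x\kappa(u)|\leq C\eps w^{-4},\qquad |\del_x^2\kappa(u)|\leq C\eps\rho^{-1}w^{-4}.
\]
Suppose $\Pi h=0$ on every slice. We differentiate $\int_Xh\cdot\kappa(u)=0$ twice in $x$, and use $P_Xk(u)=0$. This gives $\Pi Ph=\Lambda h$, where
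\[
\cG(\Lambda h,u)=\int_X2\del_xh\cdot\del_x\kappa(u)+h\cdot\del_x^2\kappa(u)+\cE h\cdot\kappa(u).
\]
The identity also holds weakly for $h\in H^1$. We have
\begin{equation}\label{e:Lambda}
|\Lambda h|(x)\leq C\eps\int_{\{x\}\times X}\big(|\nabla h|+\rho^{-1}|h|\big)w^{-4}.
\end{equation}
Since $\|\zeta''\|_1\leq\eps$, the coefficients of $\Lambda$ obey the corresponding H\"older bounds on $x$-intervals of length $\rho$. By \eqref{e:integral} we get
\begin{equation}\label{e:LambdaH}
\|\Lambda h\|_{b+1}\leq C\eps\|h\|_{C^{1,\alpha}_b}.
\end{equation}

The goal of this section is the following.

\begin{prop}\label{p:linear}
Let $\eps$ be small and $\zeta$ admissible. For each $f\in C^{0,\alpha}_{b+2}$ there are a unique $h\in C^{2,\alpha}_b$ and a unique $\nu:\R\to\cP$ such that
\begin{equation}\label{e:linear}
Ph=f+k(\nu),\qquad \Pi h=0 .
\end{equation}
They satisfy $\nu=\Lambda h-\Pi f$ and $\|h\|_{C^{2,\alpha}_b}\leq C\|f\|_{C^{0,\alpha}_{b+2}}$.
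\end{prop}

\subsection{The a priori estimate}

\begin{lemma}\label{l:liouville}
Let $J$ be $\R$ or a closed half-line, and fix $\xi\in\cK\setminus\{0\}$. Suppose that $h$ solves $(-\del_x^2+P_X)h=0$ on the product $J\times X_\xi$ and vanishes on the boundary. If $\Pi h=0$ and $|h|\leq w^{-b}$, then $h=0$.
\end{lemma}

\begin{proof}
Let $\chi=\chi_1(x/T)\chi_1(w/T)$, where $\chi_1$ is a cutoff equal to one on $[-1,1]$ and supported in $[-2,2]$. Integration by parts gives
\[
\int|\del_x(\chi h)|^2+\IP{P_X(\chi h),\chi h}=\int|\nabla\chi|^2|h|^2\leq CT^{-2}\cdot T\cdot T^{4-2b}.
\]
Since $\Pi h=0$, we have $|\Pi(\chi h)|\leq C\int_{w\geq T}w^{-b-4}\leq CT^{-b}$ on each slice. Lemma \ref{l:coercive} now yields
\[
\int w^{-2}|\chi h|^2\leq CT^{3-2b}+CT^{1-2b}.
\]
The right side tends to zero as $T\to\infty$, because $b>3/2$.
\end{proof}

Let $M_L=[-L,L]\times X$ and $M_\infty=M$.

\begin{lemma}\label{l:apriori}
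Let $\eps$ be small and $\eps^{-1}\leq L\leq\infty$. Suppose that $h$ is locally in $W^{2,p}$ up to the boundary of $M_L$ for all $p<\infty$, vanishes on $\del M_L$, and solves \eqref{e:linear}. If
\[
m=\sup w^b|h|,\qquad m'=\sup\rho w^b|\nabla h|,\qquad F=\sup w^{b+2}|f|
\]
are finite, then $m+m'\leq CF$.
\end{lemma}

\begin{proof}
Applying $\Pi$ to \eqref{e:linear} gives $\nu=\Lambda h-\Pi f$. By \eqref{e:Lambda} and \eqref{e:integral},
\[
|\nu|\leq C\rho^{-b}\big(F+\eps(m+m')\big),\qquad |k(\nu)|\leq C\big(F+\eps(m+m')\big)w^{-b-2}.
\]
Note that $\rho\leq C\eps L$ on $M_L$. Interior and boundary gradient estimates on balls of radius $c\rho$ give $m'\leq C(m+F+\eps m')$. Hence
\begin{equation}\label{e:mprime}
m'\leq C(m+F),\qquad |k(\nu)|\leq C(F+\eps m)w^{-b-2}.
\end{equation}

We next treat the region $\Omega=\{w\geq R\rho\}$. Since $\tr K=0$, on functions we have $\Delta_g=\del_x^2+\Delta_{\gamma_x}$. By \eqref{e:generic}, $|\del_x^2w^{-b}|\leq C\eps w^{-b-2}$. As $b(2-b)=7/16$, \eqref{e:laplace} shows that for $R$ large and $\eps$ small,
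\begin{equation}\label{e:barrier}
-\Delta_gw^{-b}\geq\tfrac14w^{-b-2}\qquad\text{on }\Omega .
\end{equation}
Kato's inequality, \eqref{e:K} and \eqref{e:mprime} give
\[
-\Delta_g|h|\leq C\big(F+\eps m+R^{-2}m\big)w^{-b-2}\qquad\text{on }\Omega .
\]
The tensor $h$ tends to zero at infinity, because $w$ is proper. Fix $R$ large enough. For small $\eps$ the maximum principle then gives
\begin{equation}\label{e:outer}
m\leq2\sup_{w\leq R\rho}w^b|h|+CF .
\end{equation}

It remains to show that $m\leq CF$. If this fails, there are $\eps_j\to0$, admissible paths $\zeta_j$, lengths $L_j$ and solutions $h_j$ with $m=1$ and $F\to0$. By \eqref{e:outer} there are points $q_j=(x_j,p_j)$ with $w\leq R\rho$ and $w^b|h_j|\geq1/3$. Rescale lengths by $\rho(x_j)^{-1}$, and multiply $h_j$ by $\rho(x_j)^b$.

Along a subsequence, $\zeta_j(x_j)/\rho(x_j)^2\to\xi\in\cK\setminus\{0\}$. By \eqref{e:K} and $L_j/\rho(x_j)\to\infty$, the manifolds based at $q_j$ converge to a product $J\times X_\xi$, with $J$ a line or a half-line. The rescaled right side of \eqref{e:linear} tends to zero by \eqref{e:mprime}. So the tensors converge in $C^1_{loc}$, up to the boundary, to a nonzero solution $h$ of $(-\del_x^2+P_X)h=0$ with $|h|\leq w^{-b}$. Dominated convergence gives $\Pi h=0$. This contradicts Lemma \ref{l:liouville}.
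\end{proof}

\subsection{Proof of Proposition \ref{p:linear}}

Uniqueness is the case $L=\infty$ of Lemma \ref{l:apriori}. For existence we first work on $M_L$ with $L$ finite. In this step constants may depend on $L$.

Consider the closed subspace of $H^1_0(M_L)$ on which $\Pi h=0$. By Lemma \ref{l:coercive} and \eqref{e:K}, for small $\eps$ its elements satisfy
\[
\int\IP{Ph,h}\geq c\int|\nabla h|^2+w^{-2}|h|^2 .
\]
The right side controls the $H^1$ norm, by the Poincar\'e inequality in $x$. As $f\in L^2(M_L)$, the Lax--Milgram theorem gives an $h$ in this subspace such that $Ph-f$ annihilates the subspace. Testing with $\psi-k(\Pi\psi)$, for arbitrary $\psi\in H^1_0$, shows that \eqref{e:linear} holds weakly with $\nu=\Lambda h-\Pi f$.

By \eqref{e:Lambda} we have $\nu\in L^2([-L,L])$, so $h\in H^2(M_L)$. Then $\nabla h$ is bounded in $L^2$ on each slice, so $\nu$ is bounded. Local $W^{2,p}$ estimates show that $h$ is bounded in $C^1$ and tends to zero at infinity. Since $\rho$ is bounded on $M_L$, we obtain
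\[
-\Delta_g|h|\leq|f|+|k(\nu)|+C|\Rm_g||h|\leq C_Lw^{-b-2}.
\]
By \eqref{e:barrier} and the maximum principle, $m<\infty$. Local gradient estimates give $m'<\infty$.

Thus Lemma \ref{l:apriori} applies, with a constant independent of $L$. Letting $L\to\infty$ along a subsequence gives a solution of \eqref{e:linear} on $M$ with $m\leq CF$ and $|Ph|\leq CFw^{-b-2}$. Interior $W^{2,p}$ estimates at scale $w$ bound $\|h\|_{C^{1,\alpha}_b}$ by $CF$. By \eqref{e:LambdaH} and Lemma \ref{l:holder},
\[
\|k(\nu)\|_{C^{0,\alpha}_{b+2}}\leq C\|\nu\|_b\leq C\|f\|_{C^{0,\alpha}_{b+2}}.
\]
Schauder estimates at scale $w$ complete the proof. \qed

\section{Solving the Einstein equation}

In this section we prove the following existence result. We first solve the gauged equation modulo the obstructions, then choose the path so that they vanish, and finally remove the gauge term.

\begin{thm}\label{t:exist}
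For small $\eps$ there are an admissible path $\zeta$ and a tensor $h$ with $\|h\|_{C^{2,\alpha}_b}\leq C\eps^2$ such that $g+h$ is Ricci-flat.
\end{thm}

\subsection{The equation modulo obstructions}

For $\hat g=g+h$, let $W^k=\hat g^{ij}(\hat\Gamma^k_{ij}-\Gamma^k_{ij})$ be the DeTurck vector field of $\hat g$ relative to $g$. Then
\[
\Phi(h):=\Ric_{\hat g}-\tfrac12L_W\hat g=\Ric_g+\tfrac12Ph+Q(h).
\]
Here $Q(h)$ is a sum of terms $h*\nabla^2h$, $\nabla h*\nabla h$ and $\Rm*h*h$, with coefficients depending smoothly on $h$. For small $h,h'$ it follows that
\begin{equation}\label{e:Q}
\|Q(h)-Q(h')\|_{C^{0,\alpha}_{2b+2}}\leq C\big(\|h\|_{C^{2,\alpha}_b}+\|h'\|_{C^{2,\alpha}_b}\big)\|h-h'\|_{C^{2,\alpha}_b}.
\end{equation}

\begin{prop}\label{p:modulo}
For each admissible $\zeta$ there is a unique pair $(h,\nu)$ with $\|h\|_{C^{2,\alpha}_b}\leq\eps$ such that
\begin{equation}\label{e:modulo}
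\Phi(h)=\tfrac12k(\nu-\zeta''),\qquad \Pi h=0 .
\end{equation}
It satisfies $\|h\|_{C^{2,\alpha}_b}\leq C\eps^2$ and $\|\nu\|_{b+1}\leq C\eps^3$.
\end{prop}

\begin{proof}
By Proposition \ref{p:ricci}, the first equation in \eqref{e:modulo} reads
\[
Ph=-2E-2Q(h)+k(\nu).
\]
Proposition \ref{p:linear}, Lemma \ref{l:holder} and \eqref{e:Q} turn this into a fixed point problem for a contraction of the ball of radius $\eps$. The fixed point has norm at most $C\eps^2$.

Since $\Pi E=0$, we have $\nu=\Lambda h+2\Pi Q(h)$. By \eqref{e:LambdaH}, $\|\Lambda h\|_{b+1}\leq C\eps^3$. By Lemma \ref{l:holder} and \eqref{e:Q}, $\|\Pi Q(h)\|_{2b}\leq C\eps^4$. As $2b\geq b+1$, the bound for $\nu$ follows.
\end{proof}

\subsection{Choosing the path}

Let $\mathcal A=\{\lambda:\|\lambda\|_{b+1}\leq\eps^{5/2}\}$, with the topology of locally uniform convergence. This set is convex, and it is compact by the Arzel\`a--Ascoli theorem. Each $\lambda\in\mathcal A$ is the second derivative of exactly one admissible path, given by
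\[
\zeta'(x)=\eps\zeta_1-\int_x^\infty\lambda,\qquad \zeta(0)=\zeta_0 .
\]
Let $\mathcal T\lambda$ be the function $\nu$ which Proposition \ref{p:modulo} assigns to this path. For small $\eps$ we have $C\eps^3\leq\eps^{5/2}$, so $\mathcal T$ maps $\mathcal A$ to itself.

We claim that $\mathcal T$ is continuous. Suppose $\lambda_j\to\lambda$. By dominated convergence the paths converge in $C^2_{loc}$, and hence so do the metrics $g_j$ on the fixed manifold $\R\times X_{\zeta_0}$. Any subsequence of $(h_j,\nu_j)$ has a further subsequence converging in $C^2_{loc}\times C^0_{loc}$. The limit $(h,\nu)$ solves \eqref{e:modulo} for the limiting path, where $\Pi h=0$ follows again by dominated convergence. It also satisfies $\|h\|_{C^{2,\alpha}_b}\leq C\eps^2\leq\eps$. By uniqueness $\nu=\mathcal T\lambda$, which proves the claim.

The Schauder--Tychonoff theorem now gives a fixed point of $\mathcal T$. For the corresponding path we have $\nu=\zeta''$, and therefore $\Phi(h)=0$.

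\subsection{Proof of Theorem \ref{t:exist}}

We have found $\hat g=g+h$ with $\Ric_{\hat g}=\frac12L_W\hat g$. Moreover
\[
|W|\leq C\eps^2w^{-b-1},\qquad |\Ric_{\hat g}|\leq C\eps^2w^{-b-2}.
\]
The contracted Bianchi identity holds weakly for a $C^2$ metric, and it gives $\Delta_{\hat g}W+\Ric_{\hat g}(W)=0$. By \eqref{e:integral},
\[
\int_Mw^{-2}|W|^2\leq C\int_\R\rho^{-2b}\,dx<\infty .
\]
Let $\chi=\chi_1(w/T)$, which has compact support. We test the equation with $\chi^2W$, and apply the Hardy inequality \eqref{e:hardy} to $|\chi W|$ on each slice. This gives
\[
c\int w^{-2}|\chi W|^2\leq\int|\hat\nabla(\chi W)|^2\leq C\eps^2\int w^{-2}|\chi W|^2+C\int_{w\geq T}w^{-2}|W|^2 .
\]
For small $\eps$ we absorb the first term on the right and let $T\to\infty$. We conclude that $W=0$, so $\hat g$ is Ricci-flat. It is real analytic in harmonic coordinates \cite{DK}. These define a smooth structure which is $C^3$ compatible with the original one, and hence diffeomorphic to it. \qed

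\section{Applications}

From now on $g_\eps=g+h$ is the metric of Theorem \ref{t:exist}. It is complete, being uniformly equivalent to $g$. By \eqref{e:K},
\begin{equation}\label{e:decay}
|\Rm_{g_\eps}|\leq Cw^{-2}.
\end{equation}

\subsection{Proof of Theorem \ref{t:main} and Corollary \ref{c:bubble}}

We begin with item (3). Along $\R\times\{p\}$ we have $w\leq C_p\rho$. After rescaling lengths by $\rho(x)^{-1}$, the first two $x$-derivatives of $\gamma_x$ are $O(\eps/\rho)$ by \eqref{e:K}, while $h$ is $O(\eps^2\rho^{-b})$ in $C^{2,\alpha}$. Both tend to zero in each of the two limits. By \eqref{e:path}, $\zeta(t/\eps)\to\ell(t)$ as $\eps\to0$. By admissibility, $\zeta(x)/(\eps x)\to\zeta_1$ as $x\to+\infty$. This gives convergence in $C^2$, which improves to smooth convergence because the metrics are Ricci-flat.

Next we show that
\begin{equation}\label{e:cone}
(M,R^{-2}g_\eps,(0,p))\to\R\times\R^4/\Gamma\qquad\text{as }R\to\infty,
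\end{equation}
both for fixed $\eps$ and for $\eps=R^{-1}$. We compare $g_\eps$ with the product $\bar g=dx^2+\gamma_0$, for which the statement is clear.

Fix $A$ large and $\delta>0$ small, and work in $\{|x|\leq AR\}$. There $w$ differs from its value at $x=0$ by $o(R)$. Since $|K|\leq C\eps w^{-2}$ and $|h|\leq C\eps^2w^{-b}$, we have $g_\eps=(1+o(1))\bar g$ outside the tube $\{w\leq\delta R\}$. For both metrics the slices of this tube have diameter at most $C\delta R$. Moreover $|dx|\leq1+o(1)$ outside a set of diameter $o(R)$. So for either metric, the part of a curve between its first and last visits to the tube can be rerouted along the boundary of the tube, at the cost of $C\delta R+o(R)$ in length. It follows that on balls of radius $AR/10$ the two distance functions differ by at most $C\delta R+o(R)$. This proves \eqref{e:cone}.

For fixed $\eps$, \eqref{e:cone} and the same comparison for volumes give item (1). For $\eps=R^{-1}$, \eqref{e:cone} and item (3) give Corollary \ref{c:bubble}.

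Finally we prove item (2). Since $w$ is proper, \eqref{e:decay} shows that the curvature tends to zero at infinity. If $g_\eps$ split off a factor $\R$, then $|\Rm|$ would be invariant under translation, and so would vanish. This is impossible, because $M$ is simply connected and $H_2(M)\neq0$. By the Cheeger--Gromoll theorem \cite{CG}, there is no line.

If the holonomy were reducible, the de Rham decomposition would have a Ricci-flat factor of dimension at most two. Such a factor is flat, and we have just excluded this. A nonflat Ricci-flat metric is not locally symmetric, so Berger's classification \cite{Be} leaves only $SO(5)$. \qed

\subsection{Proof of Corollary \ref{c:killing}}

We first show that $X_\xi$ has no Killing field when $\Gamma$ is not cyclic and $\xi\in\cP^\circ$ has rank at least two. A Killing field $Z$ acts on the parallel self-dual forms by $L_Z\omega_i=\sum_ja_{ij}\omega_j$, with $a$ antisymmetric. The left side is exact, so $\sum_ja_{ij}\xi_j=0$ by Lemma \ref{l:variation} and (K3). If $a\neq0$ then $a$ has rank two, and so $\xi$ has rank at most one. Hence $a=0$, and $Z$ preserves each $\omega_i$.

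Suppose $Z\neq0$. Rescale $X_\xi$ around points tending to infinity, and normalize the $1$-jet of $Z$ at these points. The limit is a nonzero $\Gamma$-invariant Killing field on $\C^2\setminus\{0\}$ which preserves the $\omega_i$. As $\Gamma$ fixes no nonzero vector, it is given by an element of $\mathfrak{su}(2)$ commuting with $\Gamma$. A noncyclic finite subgroup of $SU(2)$ acts irreducibly on $\C^2$, so this element vanishes by Schur's lemma. This is a contradiction. Since $X_\xi$ has no flat factor, it follows that the only Killing fields of $\R\times X_\xi$ are the multiples of $\del_x$.

Now suppose that $g_{\eps_j}$ has a Killing field $Z_j\neq0$ for a sequence $\eps_j\to0$. Choose $p\in X_{\zeta_0}$ at which the curvature is nonzero. The orbit $O_j$ of $(0,p)$ under $Z_j$ lies in $\{|\Rm|\geq c\}$. By \eqref{e:decay} it lies in the compact set $\{w\leq C\}$, on which $|\eps_jx|\leq C$.

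Let $q_j\in O_j$ be arbitrary. As in the proof of item (3), the manifolds based at $q_j$ subconverge smoothly to $\R\times X_{\ell(t)}$ for some $t$. The fields $Z_j$, normalized by their $1$-jets at $q_j$, subconverge to a nonzero multiple of $\del_x$. Hence for large $j$ we have $|dx(Z_j)|\geq\frac12|Z_j|>0$ at every point of $O_j$. But $|Z_j|$ is constant along $O_j$, so $x$ is unbounded on $O_j$, a contradiction.

Thus the isometry group of $g_\eps$ is discrete for small $\eps$. It preserves the nonempty compact set $\{|\Rm|\geq c\}$, so it is compact, and therefore finite. \qed

\begin{thebibliography}{99}

\bibitem{BKN} S. Bando, A. Kasue, H. Nakajima, \emph{On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth}, Invent. Math. 97 (1989).

\bibitem{Be} A. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem{Bi} O. Biquard, \emph{D\'esingularisation de m\'etriques d'Einstein. I}, Invent. Math. 192 (2013).

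\bibitem{Bo} C. B\"ohm, \emph{Non-compact cohomogeneity one Einstein manifolds}, Bull. Soc. Math. France 127 (1999).

\bibitem{Br} S. Brendle, \emph{On the construction of solutions to the Yang--Mills equations in higher dimensions}, preprint, 2003.

\bibitem{CGH} D. Calderbank, P. Gauduchon, M. Herzlich, \emph{Refined Kato inequalities and conformal weights in Riemannian geometry}, J. Funct. Anal. 173 (2000).

\bibitem{CG} J. Cheeger, D. Gromoll, \emph{The splitting theorem for manifolds of nonnegative Ricci curvature}, J. Differential Geom. 6 (1971).

\bibitem{CN} J. Cheeger, A. Naber, \emph{Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. 182 (2015).

\bibitem{CR} R. Conlon, F. Rochon, \emph{New examples of complete Calabi--Yau metrics on $\C^n$ for $n\geq3$}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021).

\bibitem{DK} D. DeTurck, J. Kazdan, \emph{Some regularity theorems in Riemannian geometry}, Ann. Sci. \'Ec. Norm. Sup\'er. 14 (1981).

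\bibitem{FNS} X. Fu, A. Naber, J. Streets, \emph{Codimension four regularity of generalized Einstein structures}, arXiv preprint, 2021.

\bibitem{GN} T. Gocho, H. Nakajima, \emph{Einstein--Hermitian connections on hyper-K\"ahler quotients}, J. Math. Soc. Japan 44 (1992).

\bibitem{HHM} T. Hausel, E. Hunsicker, R. Mazzeo, \emph{Hodge cohomology of gravitational instantons}, Duke Math. J. 122 (2004).

\bibitem{HO} Y. Huang, T. Ozuch, \emph{Regularity of Einstein $5$-manifolds via $4$-dimensional gap theorems}, arXiv:2512.21317.

\bibitem{JN} W. Jiang, A. Naber, \emph{$L^2$ curvature bounds on manifolds with bounded Ricci curvature}, Ann. of Math. 193 (2021).

\bibitem{JK} D. Joyce, S. Karigiannis, \emph{A new construction of compact torsion-free $G_2$-manifolds by gluing families of Eguchi--Hanson spaces}, J. Differential Geom. 117 (2021).

\bibitem{Kr} P. Kronheimer, \emph{The construction of ALE spaces as hyper-K\"ahler quotients}, J. Differential Geom. 29 (1989).

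\bibitem{Li} Y. Li, \emph{A new complete Calabi--Yau metric on $\C^3$}, Invent. Math. 217 (2019).

\bibitem{Ma} N. Manton, \emph{A remark on the scattering of BPS monopoles}, Phys. Lett. B 110 (1982).

\bibitem{Oz} T. Ozuch, \emph{Noncollapsed degeneration of Einstein $4$-manifolds, II}, Geom. Topol. 26 (2022).

\bibitem{Ru} P. Ruback, \emph{The motion of Kaluza--Klein monopoles}, Comm. Math. Phys. 107 (1986).

\bibitem{Sz} G. Sz\'ekelyhidi, \emph{Degenerations of $\C^n$ and Calabi--Yau metrics}, Duke Math. J. 168 (2019).

\end{thebibliography}

\end{document}
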